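\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathcal]{eucal}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mi}{\mathcal{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\triv}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\bar u}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\fix}{fix}
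\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[Representation growth and the principal series]{On the linear representation growth of $\SL(n)$ and the principal series of $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $n\ge 3$ the group $\SL_n(\Z)$ has at most $C_\eps N^{1+\eps}$ irreducible representations of dimension at most $N$, with $C_\eps$ independent of $n$. The exponent $1$ cannot be lowered in this statement. It comes from an estimate for the character degrees of $\GL_n(\cO)$, where $\cO$ is the ring of integers of an arbitrary non-archimedean local field $F$, and this estimate also bounds representation growth independently of the rank in every positive characteristic. For $F$ of characteristic zero we show in addition that an irreducible representation $\tau$ of $\GL_n(\cO)$ occurs in a given irreducible representation of $\GL_n(F)$ with multiplicity $O((\dim\tau)^{1/2+\eps})$.
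\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Overview}
Let $\cO$ be the ring of integers of a non-archimedean local field $F$. Write $\mi=\pi\cO$ for its maximal ideal, $\cO_\ell=\cO/\mi^\ell$ and $q=|\cO_1|$. On restriction to $G=\GL_n(\cO)$, every unramified principal series representation of $\GL_n(F)$ becomes $V=\ind_B^G(\triv)$, where $B$ is the upper triangular subgroup of $G$. Casselman \cite{Cas} decomposed $V$ for $n=2$. For $n=3$ this was done by Onn and Singla \cite{OS}, after work of Campbell and Nevins \cite{CN}, and they went on to count the constituents of $V$ according to their dimensions.

For general $n$ there is no list of the irreducible representations of $G$, and their classification is a wild problem; see the survey \cite{Sta}. The counting questions remain. How many irreducible representations of dimension at most $N$ are there, and how many times do they occur in $V$? The first question also governs the representation growth of arithmetic groups such as $\SL_n(\Z)$. In this paper we bound both quantities, with exponents that do not depend on $n$.

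\subsection{The representation growth of $\SL(n)$}\label{subsec:known}
For a group $\Gamma$ let $R_N(\Gamma)$ be the number of its irreducible complex representations of dimension at most $N$, taken to be continuous if $\Gamma$ is profinite. Let
\[
\zeta_\Gamma(s)=\sum_{\tau\in\Irr\Gamma}(\dim\tau)^{-s},\qquad
\alpha(\Gamma)=\limsup_{N\to\infty}\frac{\log R_N(\Gamma)}{\log N}.
\]
For the groups considered here, $\alpha(\Gamma)$ is the abscissa of convergence of $\zeta_\Gamma$. Let $O_S$ denote the ring of $S$-integers of a global field $k$, where $S$ is a finite non-empty set of places containing the archimedean ones. The study of $\alpha(\SL_n(O_S))$ was begun by Lubotzky and Martin \cite{LM} and by Larsen and Lubotzky \cite{LL}. The results closest to ours are the following.

\begin{enumerate}
\item[(R1)] In small rank the abscissa has been computed. One has $\alpha(\SL_2(\cO))=1$ for odd $q$ \cite{JZ}, and $\alpha(\SL_3(\cO))=2/3$ in residue characteristic greater than $3$ \cite{AKOV1,OPS}. Moreover $\alpha(\SL_3(O_S))=1$ if $k$ has characteristic zero \cite{AKOV1} or greater than $3$ \cite{OPS}.

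\item[(R2)] The abscissa does not tend to zero with the rank. Indeed, $\alpha(\SL_n(\cO))\ge 1/15$ for all $n\ge2$ \cite{LL}.

\item[(R3)] In characteristic zero it is bounded above. Aizenbud and Avni \cite{AA1,AA2} proved that $\alpha(\SL_n(\Z_p))$ and $\alpha(\SL_n(\Z))$ are at most $22$ for $n\ge3$, and Budur \cite{Bud} replaced $22$ by $2$.
\end{enumerate}
The proofs of (R3) show that certain representation varieties have rational singularities. They do not apply to a fixed positive characteristic when $n$ grows, and they do not give constants independent of $n$.

\subsection{Description of results and organization of the paper}
Our main result is that the growth is at most linear.

\begin{thm}\label{thm:growth} \
\begin{enumerate}
\item[(a)] For every $\eps>0$ there is a constant $C_\eps$ such that
\[
R_N(\SL_n(\Z))\le C_\eps N^{1+\eps}\qquad\text{for all $n\ge3$ and $N\ge1$.}
\]
For every $s>1$ one has $\zeta_{\SL_n(\Z)}(s)\to1$ as $n\to\infty$.
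\item[(b)] Let $n\ge4$ and let $k$ be a global field. If the characteristic of $k$ does not divide $n$, then $\alpha(\SL_n(O_S))\le1$. In all cases $\alpha(\SL_n(O_S))\le 1+\frac{3}{n-2}$.
\item[(c)] Let $n\ge4$. If the characteristic of $F$ does not divide $n$, then $\alpha(\SL_n(\cO))<1$.
\end{enumerate}
\end{thm}

Characteristic zero is allowed in (b) and (c), and there is no condition on the residue characteristic. By (R1), no exponent smaller than $1$ works in (a) for all $n\ge 3$. We do not determine the abscissa of any individual group with $n\ge4$. The strict inequality in (c) has a geometric consequence: the word map $g_1^2g_2^2g_3^2$ on $\SL_n$ is flat and its fibres have rational singularities (Corollary~\ref{cor:word}).

Theorem~\ref{thm:growth} is deduced from a statement about finite groups which needs no hypothesis on $\cO$. For $\ell\ge1$, call an irreducible representation of $\GL_n(\cO_\ell)$ \emph{primitive} if it is non-trivial on the kernel of $\SL_n(\cO_\ell)\to\SL_n(\cO_{\ell-1})$. Let $Z_{n,\ell}(s)$ be the sum of $(\dim\tau)^{-s}$ over the primitive representations $\tau$.

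\begin{thm}\label{thm:finite}
There are constants $C_n$, depending only on $n$, and $C_s$, depending only on $s>1$, such that for all $\cO$, all $n\ge4$ and all $\ell\ge1$
\[
Z_{n,\ell}(1)\le C_n\,\ell^{3n},\qquad
Z_{n,\ell}(s)\le C_s\,\ell\, q^{-(s-1)(n-1)\ell}.
\]
\end{thm}

Our last result concerns the principal series.

\begin{thm}\label{thm:principal}
Assume that $F$ has characteristic zero. Let $\Pi$ be a smooth representation of $\GL_n(F)$ of finite length, for instance an unramified principal series representation. The number of irreducible constituents of $\Pi|_{\GL_n(\cO)}$ of dimension at most $N$, counted with multiplicity, is $O_{\Pi,\eps}(N^{1/2+\eps})$. In particular,
\[
\dim\Hom_{\GL_n(\cO)}(\tau,\Pi)=O_{\Pi,\eps}\big((\dim\tau)^{1/2+\eps}\big)\qquad(\tau\in\Irr\GL_n(\cO)).
\]
\end{thm}

Thus the zeta function $\zeta_{G,V}(s)$, which was introduced in \cite{OS} for $n=3$ and studied in a general setting by Kionke and Klopsch \cite{KK}, converges for $\mathrm{Re}(s)>1/2$ for every $n$. The real groups behave differently. In the spherical principal series of $\GL_n(\R)$, there are $\mathrm O(n)$-types $\tau$ with multiplicity of the order of $\dim\tau$.

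To prove Theorem~\ref{thm:finite} we restrict repeatedly to mirabolic subgroups, as in the theory of derivatives of Gelfand--Kazhdan and Bernstein--Zelevinsky \cite{BZ}. Over $\cO$ this leads to the congruence subgroups familiar from the theory of newforms. In Section~\ref{sec:levels} we attach two levels to a representation of such a group. In Section~\ref{sec:descent} we show that one level measures the drop in dimension at each step, while the other bounds the number of representations that the step fails to distinguish. An involution of Atkin--Lehner type interchanges the two, so we can always arrange for the first to be the larger. This is the source of the exponent $1$. In Section~\ref{sec:inequality} we add up the steps, and in Section~\ref{sec:growth} we deduce Theorem~\ref{thm:growth}. Section~\ref{sec:principal} proves Theorem~\ref{thm:principal} by the orbit method and is independent of the preceding ones.

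\subsection{Notation, conventions and tools}
Representations of compact groups are smooth, Haar measures on them have mass one, and $\chi_\xi$ is the character of $\xi$. We fix a character $\psi$ of $F$ which is trivial on $\cO$ and non-trivial on $\mi^{-1}$. We write $t_+=\max\{t,0\}$, $U^0=\cO^\times$, and $U^z=1+\mi^z$ for $z\ge1$. Let $G_m=\GL_m(\cO)$, let $K_m^b$ be the kernel of reduction modulo $\mi^b$, and let $S_m^b=K_m^b\cap\SL_m(\cO)$. In particular $S_m^0=\SL_m(\cO)$.

We use the following bound for the number of constituents of an induced representation. Let $H$ be an open subgroup of a profinite group $\Gamma$, and let $\fix(g)$ be the number of fixed points of $g$ on $H\backslash\Gamma$. Then, for $\xi\in\Irr H$,
\begin{equation}\label{eq:tool}
\big|\{\eta\in\Irr\Gamma\mid \xi\subset\eta|_H\}\big|\le\int_H|\chi_\xi(h)|^2\fix(h)\,dh .
\end{equation}
Indeed, the left side is at most $\int_\Gamma|\ind\chi_\xi|^2$. The value $(\ind\chi_\xi)(g)$ is a sum of $\fix(g)$ terms, so $|\ind\chi_\xi|^2\le\fix\cdot\ind(|\chi_\xi|^2)$ by the Cauchy--Schwarz inequality. Frobenius reciprocity now gives \eqref{eq:tool}.

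\section{Mirabolic congruence subgroups and their two levels}\label{sec:levels}

Let $e$ be the row vector $(0,\dots,0,1)\in\cO^m$. For $m\ge1$ and $a\ge0$ let
\[
\Gamma_m(a)=\{g\in G_m\mid eg\equiv e \bmod\mi^a\},\qquad Q_m=\{g\in G_m\mid eg=e\}.
\]
Thus $\Gamma_m(0)=G_m$ and $\Gamma_1(a)=U^a$. Assume from now on that $m\ge2$. For a column $v$ and a row $w$ of length $m-1$ put
\[
u(v)=\begin{bmatrix}I&v\\&1\end{bmatrix},\qquad \ub(w)=\begin{bmatrix}I&\\w&1\end{bmatrix}.
\]
We write $u(\mi^x)$ and $\ub(\mi^x)$ for the groups of such matrices in which $v$, respectively $w$, has entries in $\mi^x$. We embed $G_{m-1}$ in the upper left corner of $G_m$, so that $Q_m=u(\cO)\rtimes G_{m-1}$.

\begin{lem}\label{lem:structure} \
\begin{enumerate}
\item The group $\Gamma_m(a)$ is generated by $u(\cO)$, $\ub(\mi^a)$ and the block diagonal subgroup $G_{m-1}\times U^a$.
\item Let $d=\diag(1,\dots,1,\pi^a)$. Then $\iota(g)=d\,({}^tg)^{-1}d^{-1}$ is an automorphism of $\Gamma_m(a)$ of order two. It inverts diagonal matrices, and it interchanges $u(\mi^x)$ and $\ub(\mi^{a+x})$ for every $x\ge0$.
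\end{enumerate}
\end{lem}

\begin{proof}
Let $g=\left[\begin{smallmatrix}h&v\\w&t\end{smallmatrix}\right]\in\Gamma_m(a)$. After multiplying on the right by an element of $u(\cO)$ we may assume that $t$ is a unit. Then $g=u(v/t)\diag(h-vw/t,\,t)\,\ub(w/t)$, which proves (1). Part (2) follows from
\[
d\,{}^tg\,d^{-1}=\begin{bmatrix}{}^th&\pi^{-a}\,{}^tw\\ \pi^a\,{}^tv&t\end{bmatrix}.\qedhere
\]
\end{proof}

\begin{defn}
Let $\eta\in\Irr\Gamma_m(a)$. Its \emph{column level} $\col(\eta)$ is the least $x\ge0$ such that $\eta$ is trivial on $u(\mi^x)$. Its \emph{row level} $\row(\eta)$ is the least $y\ge0$ such that $\eta$ is trivial on $\ub(\mi^{a+y})$.
\end{defn}

By Lemma~\ref{lem:structure},
\begin{equation}\label{eq:flip}
\col(\eta\circ\iota)=\row(\eta),\qquad \row(\eta\circ\iota)=\col(\eta).
\end{equation}

\begin{lem}\label{lem:kernel}
Let $\eta\in\Irr\Gamma_m(a)$ and $b=a+\row(\eta)$. Then $\eta$ is trivial on $S_m^b$, unless $m=q=2$. In that case it is trivial on $S_2^{b+1}$.
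\end{lem}

\begin{proof}
If $b=0$, the kernel of $\eta$ contains the normal closure of $\ub(\cO)$ in $G_m$, which is $\SL_m(\cO)$. Let $b\ge1$. The group $S_m^b$ is generated by its diagonal matrices and the elementary matrices $u_{ij}(c)$ with $c\in\mi^b$.

Suppose first that $m=2$. For $v\in\cO$ and $c\in\mi^b$ put $z=vc$. The kernel contains
\begin{equation}\label{eq:beta}
\beta(v,z):=\ub\Big(\frac{-c}{1+z}\Big)\,u(v)\,\ub(c)\,u(-v)=\begin{bmatrix}1+z&-vz\\&(1+z)^{-1}\end{bmatrix}.
\end{equation}
If $q>2$, let $v$ be a unit with $v\not\equiv1\bmod\mi$ and put $b'=b$. If $q=2$, let $v=\pi$ and put $b'=b+1$. For every $z\in\mi^{b'}$ the kernel contains
\[
\beta(1,z)^{-1}\beta(v,z)=u\big((1-v)z/(1+z)\big).
\]
Hence it contains $u(\mi^{b'})$. By \eqref{eq:beta} it then contains the diagonal matrices of $S_2^{b'}$.

Suppose that $m\ge3$. The kernel contains $u_{mj}(c)$ for $j<m$ and $c\in\mi^b$. For distinct $i,j<m$ we have
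\[
[u_{im}(1),u_{mj}(c)]=u_{ij}(c),\qquad [u_{ij}(c),u_{jm}(1)]=u_{im}(c).
\]
So the kernel contains all the elementary matrices of $S_m^b$. The diagonal matrices are obtained from \eqref{eq:beta} with $v=1$, applied in the coordinates $i$ and $m$.
\end{proof}

\section{A descent}\label{sec:descent}

The characters of $u(\cO)$ are the maps $u(v)\mapsto\psi(fv)$, where $f$ is a row in $(F/\cO)^{m-1}$. Those for which $f$ has annihilator $\mi^x$ form a single $G_{m-1}$-orbit. This orbit has at least $(1-q^{1-m})q^{(m-1)x}$ elements, and it contains the character
\[
\psi_x(u(v))=\psi(\pi^{-x}v_{m-1}),
\]
whose stabilizer is $\Gamma_{m-1}(x)$. By Clifford theory, the irreducible representations of $Q_m$ above this orbit are
\[
\Phi_x(\eta')=\ind_{u(\cO)\rtimes\Gamma_{m-1}(x)}^{Q_m}(\psi_x\otimes\eta'),\qquad \eta'\in\Irr\Gamma_{m-1}(x).
\]

\begin{defn}
Let $\eta\in\Irr\Gamma_m(a)$ and $x=\col(\eta)$. A \emph{descent} of $\eta$ is a representation $\eta'\in\Irr\Gamma_{m-1}(x)$ such that $\Phi_x(\eta')\subset\eta|_{Q_m}$.
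\end{defn}

\begin{lem}\label{lem:descent}
Every $\eta\in\Irr\Gamma_m(a)$ has a descent. Let $\eta'$ be one, and let $x=\col(\eta)$.
\begin{enumerate}
\item The representation $\eta'$ occurs in $\eta|_{\Gamma_{m-1}(x)}$, and
\[
\dim\eta\ge(1-q^{1-m})\,q^{(m-1)x}\dim\eta'.
\]
\item If $m\ge3$ and $\row(\eta)\le x$, then $\row(\eta')\le a$.
\end{enumerate}
\end{lem}

\begin{proof}
By the definition of $x$, the restriction of $\eta$ to $u(\cO)$ contains a conjugate of $\psi_x$. This gives existence, and (1) is clear. In (2), the representation $\eta$ is trivial on $S_m^{a+x}$ by Lemma~\ref{lem:kernel}. Hence $\eta'$ is trivial on the subgroup $\ub(\mi^{x+a})$ of $\Gamma_{m-1}(x)$.
\end{proof}

So the column level controls the dimension. We now show that the row level controls the fibres of the descent. Put
\[
\nu_m=\min\{2,m-2\}.
\]

\begin{prop}\label{prop:fibre}
Let $a,x,y\ge0$ and $\eta'\in\Irr\Gamma_{m-1}(x)$. Let $\mathcal F$ be the set of $\eta\in\Irr\Gamma_m(a)$ with $\col(\eta)=x$ and $\row(\eta)=y$ which have $\eta'$ as a descent.
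\begin{enumerate}
\item[(a)] If $m=2$, then $|\mathcal F|\le4q^{2y}$.
\item[(b)] If $m\ge3$ and $y=0$, then $|\mathcal F|\le1$.
\item[(c)] If $m\ge3$ and $z=\max\{\col(\eta'),\row(\eta')\}$, then
\[
|\mathcal F|\le2(y+1)\,q^{\,my-\nu_m(y-z)_+}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\mathcal F$ is non-empty. Let $\xi=\Phi_x(\eta')$. Let $b=a+y$, except that $b=a+y+1$ if $m=q=2$. By Lemma~\ref{lem:kernel}, the members of $\mathcal F$ are trivial on the normal subgroup $S_m^b$. Therefore $\xi$ extends to a representation of
\[
H=Q_mS_m^b=\Gamma_m(b)
\]
which is trivial on $S_m^b$, and every member of $\mathcal F$ contains this extension. Since $S_m^b$ acts trivially on $H\backslash\Gamma_m(a)$, inequality \eqref{eq:tool} gives
\begin{equation}\label{eq:fibre1}
|\mathcal F|\le\int_{Q_m}|\chi_\xi(g)|^2\fix(g)\,dg .
\end{equation}
The map $Hg\mapsto\pi^{-a}(eg-e)$ embeds $H\backslash\Gamma_m(a)$ in the space of rows $\cO_{b-a}^m$, and it commutes with the right action of $Q_m$. In particular $\fix(g)\le q^{m(b-a)}$. As $\xi$ is irreducible, this proves (a) and (b).

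Now let $m\ge3$, so that $b-a=y$. The element $g=\left[\begin{smallmatrix}h&v\\&1\end{smallmatrix}\right]$ sends the row $(w,t)$ to $(wh,wv+t)$. Hence $\fix(g)\le q^y\chi_\omega(h)$, where $\omega$ is the permutation representation of $G_{m-1}$ on the rows $\cO_y^{m-1}$. Inflate $\omega$ to $Q_m$. The $\psi_x$-eigenspace of $\xi\otimes\omega$ is $\eta'\otimes\omega$, so \eqref{eq:fibre1} and Frobenius reciprocity give
\begin{equation}\label{eq:fibre2}
|\mathcal F|\le q^y\dim\Hom_{Q_m}(\xi,\xi\otimes\omega)
=q^y\dim\Hom_{\Gamma_{m-1}(x)}(\eta',\eta'\otimes\omega).
\end{equation}

Consider the subgroup
\[
\Delta=\left\{\begin{bmatrix}tI_{m-2}&v\\&1\end{bmatrix}\;\middle|\;t\in U^z,\ v\in(\mi^z)^{m-2}\right\}\subset\Gamma_{m-1}(x).
\]
We claim that $\Delta$ acts on $\eta'$ by scalars. Its unipotent elements act trivially, because $z\ge\col(\eta')$. The element $\diag(tI_{m-2},1)$ commutes with the block diagonal subgroup of $\Gamma_{m-1}(x)$. Its commutators with $u(\cO)$ and $\ub(\mi^x)$ lie in $u(\mi^z)$ and $\ub(\mi^{x+z})$, on which $\eta'$ is trivial. The claim follows from Lemma~\ref{lem:structure}(1) and Schur's lemma.

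Consequently every copy of $\eta'$ in $\eta'\otimes\omega$ lies in $\eta'\otimes\omega^\Delta$. The multiplicity in \eqref{eq:fibre2} is therefore at most $\dim\omega^\Delta$, which is the number of $\Delta$-orbits on $\cO_y^{m-1}$. The action is
\[
(w,w_0)\mapsto(tw,\,w_0+wv),\qquad w\in\cO_y^{m-2},\ w_0\in\cO_y .
\]
Put $\kappa=(y-z)_+$, and sort the points according to $i=\min\{\val(w),\kappa\}$, where $\val(w)$ is the least valuation of an entry of $w$. There are at most $q^{(m-1)y-(m-2)i}$ points with a given $i$. If $i<\kappa$, then $tw$ takes $[U^z:U^{y-i}]\ge\frac12q^{\kappa-i}$ values and $wv$ independently takes $q^{\kappa-i}$ values. So the orbit has at least $\frac12q^{2(\kappa-i)}$ points, and this also holds for $i=\kappa$. Hence
\[
\dim\omega^\Delta\le2\sum_{i=0}^{\kappa}q^{(m-1)y-(m-2)i-2(\kappa-i)}\le2(y+1)\,q^{(m-1)y-\nu_m\kappa}.
\]
Together with \eqref{eq:fibre2} this proves (c).
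\end{proof}

\section{An inequality}\label{sec:inequality}

In this section we prove Theorem~\ref{thm:finite}. Fix $n\ge4$ and $\ell\ge1$.

\subsection{Profiles}
Let $\tau$ be a primitive representation of $\GL_n(\cO_\ell)$. Put $x_0=0$ and $\eta_1=\tau$. For $j=1,\dots,n-1$, given $\eta_j\in\Irr\Gamma_{n-j+1}(x_{j-1})$, define
\[
x_j=\max\{\col(\eta_j),\row(\eta_j)\},\qquad y_j=\min\{\col(\eta_j),\row(\eta_j)\}.
\]
Let $\eta_j^*=\eta_j$ if $\col(\eta_j)=x_j$, and let $\eta_j^*=\eta_j\circ\iota$ otherwise. By \eqref{eq:flip}, the representation $\eta_j^*$ has column level $x_j$ and row level $y_j$. Choose a descent
\[
\eta_{j+1}\in\Irr\Gamma_{n-j}(x_j)
\]
of $\eta_j^*$. We fix these choices for each $\tau$, and call $(x_j,y_j)_{1\le j\le n-1}$ the \emph{profile} of $\tau$.

\begin{lem}\label{lem:profile}
The character $\eta_n$ of $U^{x_{n-1}}$ is trivial on $U^\ell$, and
\begin{equation}\label{eq:profile}
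x_0=0,\qquad x_1=y_1=\ell,\qquad 0\le y_j\le x_j\le\ell,\qquad y_{j+1}\le x_{j-1},
\end{equation}
where the last inequality is for $1\le j\le n-2$.
\end{lem}

\begin{proof}
Suppose that $x_{j-1}\le\ell$ and that $\eta_j$ is trivial on the diagonal matrices with entries in $U^\ell$. This holds for $j=1$. Then $\eta_j^*$ is also trivial on these matrices. The commutator of $\diag((1+\pi^\ell)I,1)$ with $u(v)$ is $u(\pi^\ell v)$, so $x_j\le\ell$. By Lemma~\ref{lem:descent}(1) the supposition holds for $j+1$. This proves the assertion on $\eta_n$ and the bounds $x_j\le\ell$.

Since $\tau$ is primitive, Lemma~\ref{lem:kernel} gives $\row(\tau)=\ell$. The representation $\tau\circ\iota$ is primitive as well, so $\col(\tau)=\ell$. Finally, $y_{j+1}\le\row(\eta_{j+1})\le x_{j-1}$ by Lemma~\ref{lem:descent}(2).
\end{proof}

To a sequence satisfying \eqref{eq:profile} we attach the integers
\begin{align*}
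D&=\sum_{j=1}^{n-1}(n-j)x_j,\\
E&=\ell-x_{n-1}+\sum_{j=1}^{n-1}(n-j+1)y_j-\sum_{j=1}^{n-2}\nu_{n-j+1}\,(y_j-x_{j+1})_+ .
\end{align*}

\begin{prop}\label{prop:count}
Every primitive representation with a given profile has dimension at least $\frac14q^D$. The number of these representations is at most
\[
8\,q^E\prod_{j\,:\,x_j\ge1}4(x_j+1).
\]
\end{prop}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:descent}(1), since $\prod_{i\ge1}(1-2^{-i})>\frac14$.

Let $N_j$ be the number of representations $\eta_j$ which arise from the $\tau$ with the given profile. By Lemma~\ref{lem:profile} we have $N_n\le q^{\ell-x_{n-1}}$. Given $\eta_{j+1}$, Proposition~\ref{prop:fibre} bounds the number of possibilities for $\eta_j^*$. Here $m=n-j+1$, $y=y_j$, and $z=x_{j+1}$ if $j\le n-2$. Given $\eta_j^*$, there are at most two possibilities for $\eta_j$, and only one if $x_j=0$. Hence $N_{n-1}\le8q^{2y_{n-1}}N_n$, and for $j\le n-2$
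\[
N_j\le\begin{cases}
N_{j+1},&\text{if $x_j=0$;}\\
4(x_j+1)\,q^{(n-j+1)y_j-\nu_{n-j+1}(y_j-x_{j+1})_+}\,N_{j+1},&\text{if $x_j\ge1$.}
\end{cases}
\]
Multiplying these inequalities gives the bound for $N_1$.
\end{proof}

\subsection{Comparing the exponents}

\begin{lem}\label{lem:ED}
Every sequence satisfying \eqref{eq:profile} has $E\le D$.
\end{lem}

\begin{proof}
Put $\delta_j=x_j-y_j\ge0$. Then $\delta_1=0$. Also $y_2\le x_0=0$, so $\delta_2=x_2$. For $1\le j\le n-2$ put
\[
b_j=y_j-(y_j-x_{j+1})_+=\min\{y_j,x_{j+1}\}.
\]
All the coefficients $\nu_{n-j+1}$ in $E$ are at least $1$, and $\nu_n=2$ because $n\ge4$. Since $(y_1-x_2)_+=\ell-x_2$, we obtain
\begin{equation}\label{eq:ED}
E-D\le x_2-\delta_{n-1}-\sum_{j=2}^{n-1}(n-j)\delta_j+\sum_{j=1}^{n-2}b_j .
\end{equation}

Let $c_j=\min\{x_j,y_{j+1}\}$ for $0\le j\le n-2$, so that $c_0=0$. For $1\le j\le n-2$ the inequality $y_{j+1}\le x_{j-1}$ gives
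\begin{align*}
c_j&\le\min\{y_j+\delta_j,\,x_{j-1}\}\le c_{j-1}+\delta_j,\\
b_j&\le\min\{y_j,\,x_{j-1}+\delta_{j+1}\}\le c_{j-1}+\delta_{j+1}.
\end{align*}
Therefore $b_j\le\delta_1+\dots+\delta_{j-1}+\delta_{j+1}$, and
\[
\sum_{j=1}^{n-2}b_j\le\delta_{n-1}+\sum_{j=2}^{n-1}(n-1-j)\delta_j .
\]
Substituting in \eqref{eq:ED} we get $E-D\le x_2-\sum_{j=2}^{n-1}\delta_j\le x_2-\delta_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $s\ge1$. By Proposition~\ref{prop:count} and Lemma~\ref{lem:ED}, a profile contributes at most
\[
8\cdot4^s\prod_{j\,:\,x_j\ge1}4(x_j+1)\,q^{-(s-1)(n-j)x_j}
\]
to $Z_{n,\ell}(s)$. We have $x_1=y_1=\ell$, and for $j\ge2$ there are at most $x_j+1$ choices of $y_j$. Hence
\begin{multline*}
Z_{n,\ell}(s)\le32\cdot4^s(\ell+1)\,q^{-(s-1)(n-1)\ell}\\
\times\prod_{i=1}^{n-2}\Big(1+4\sum_{x=1}^{\ell}(x+1)^2q^{-(s-1)ix}\Big).
\end{multline*}
For $s=1$ each factor of the product is at most $4(\ell+1)^3$, which gives the first estimate. For $s>1$ the product is bounded in terms of $s$ alone, because $\sum_{i,x\ge1}(x+1)^22^{-(s-1)ix}$ converges. This gives the second estimate.
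\end{proof}

\section{Uniform representation growth}\label{sec:growth}

\subsection{Compact groups}
Let $t_\ell$ be the index of the subgroup of $n$-th powers in $\cO_\ell^\times$. We always have $t_\ell\le q^\ell$. If the characteristic of $F$ does not divide $n$, then $t_\ell$ is bounded independently of $\ell$. If $n$ is prime to $q$, then $t_\ell\le n$.

Let $Z'_{n,\ell}(s)$ be the sum of $(\dim\theta)^{-s}$ over those $\theta\in\Irr\SL_n(\cO_\ell)$ which do not factor through $\SL_n(\cO_{\ell-1})$. Thus
\[
\zeta_{\SL_n(\cO)}(s)=1+\sum_{\ell\ge1}Z'_{n,\ell}(s).
\]

\begin{lem}\label{lem:SL}
For $s\ge0$ we have $Z'_{n,\ell}(s)\le2q^{-\ell}\,t_\ell^{\,s+2}\,Z_{n,\ell}(s)$.
\end{lem}

\begin{proof}
Let $\theta$ be as above, and let $[\tau:\theta]$ be its multiplicity in $\tau\in\Irr\GL_n(\cO_\ell)$. The subgroup generated by $\SL_n(\cO_\ell)$ and the scalars has index $t_\ell$. So if $[\tau:\theta]\ne0$, then $\tau$ is primitive, $\dim\tau\le t_\ell\dim\theta$, and the restriction of $\tau$ to $\SL_n(\cO_\ell)$ has length at most $t_\ell$. Inducing $\theta$ gives $\sum_\tau[\tau:\theta]\dim\tau=|\cO_\ell^\times|\dim\theta$. Therefore
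\[
(\dim\theta)^{-s}=\frac1{|\cO_\ell^\times|}\sum_\tau\frac{[\tau:\theta]\dim\tau}{(\dim\theta)^{s+1}}
\le\frac{t_\ell^{\,s+1}}{|\cO_\ell^\times|}\sum_\tau[\tau:\theta](\dim\tau)^{-s}.
\]
Now sum over $\theta$ and use $|\cO_\ell^\times|\ge q^\ell/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}(c)]
By Theorem~\ref{thm:finite} and Lemma~\ref{lem:SL} we have $Z'_{n,\ell}(1)=O(\ell^{3n}q^{-\ell})$. The irreducible representations of $\SL_n(\cO_\ell)$ have dimension at most $q^{n^2\ell/2}$. Hence $\zeta_{\SL_n(\cO)}(s)$ converges for $s>1-2/n^2$.
\end{proof}

\subsection{Arithmetic groups}
Let $n\ge3$. The congruence kernel of $\SL_n(O_S)$ is finite, and it is trivial for $O_S=\Z$ \cite{BMS}. Together with superrigidity, this implies that $\alpha(\SL_n(O_S))$ is the abscissa of convergence of the Euler product
\begin{equation}\label{eq:euler}
\zeta_{\SL_n(\C)}(s)^{d}\prod_{v\notin S}\zeta_{\SL_n(O_v)}(s),
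\end{equation}
and that for $O_S=\Z$ the product equals $\zeta_{\SL_n(\Z)}(s)$; see \cite{LL}. Here $O_v$ is the completion at $v$, and the first factor counts rational representations. The exponent is $d=[k:\Q]$ for a number field and $d=0$ for a function field.

By \cite{GLM}, the group $\SL_n(\C)$ has at most $N$ irreducible rational representations of dimension at most $N$. The non-trivial ones have dimension at least $n$. Hence, for $s>1$,
\begin{equation}\label{eq:witten}
\zeta_{\SL_n(\C)}(s)\le1+\sum_{i\ge2}\max\{i,n\}^{-s}.
\end{equation}
The right side is finite and tends to $1$ as $n\to\infty$. For the other factors, Theorem~\ref{thm:finite} and Lemma~\ref{lem:SL} give, for $n\ge4$ and $s>1$,
\begin{equation}\label{eq:localfactor}
\zeta_{\SL_n(\cO)}(s)\le1+2C_s\sum_{\ell\ge1}\ell\,t_\ell^{\,s+2}\,q^{-\ell(1+(s-1)(n-1))}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:growth}(b)]
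Let $q_v$ be the residue cardinality at $v$, and recall that $\sum_vq_v^{-\sigma}$ converges for $\sigma>1$. Let $s>1$, and suppose that the characteristic of $k$ does not divide $n$. By \eqref{eq:localfactor} every factor in \eqref{eq:euler} is finite. At all but finitely many places $t_\ell\le n$, and there the factor is $1+O(q_v^{-1-(s-1)(n-1)})$, uniformly in $v$. So the product converges.

In general we insert $t_\ell\le q^\ell$ in \eqref{eq:localfactor} and get
\begin{equation}\label{eq:crude}
\zeta_{\SL_n(\cO)}(s)\le1+2C_s\sum_{\ell\ge1}\ell\,q^{-\ell\sigma},\qquad \sigma=(n-2)s-n .
\end{equation}
The product converges if $\sigma>1$, that is, if $s>1+\frac3{n-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}(a)]
Fix $s=1+\eps$. As $n\to\infty$, the exponent $\sigma$ in \eqref{eq:crude} tends to infinity, so $\sum_p\sum_{\ell\ge1}\ell p^{-\ell\sigma}\to0$. With \eqref{eq:witten} this shows that $\zeta_{\SL_n(\Z)}(s)\to1$. Each value $\zeta_{\SL_n(\Z)}(s)$ is finite, by (b) for $n\ge4$ and by (R1) for $n=3$. So these values have a finite supremum $C_\eps$, and
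\[
R_N(\SL_n(\Z))\le\zeta_{\SL_n(\Z)}(s)\,N^s\le C_\eps N^{1+\eps}.\qedhere
\]
\end{proof}

\subsection{Two consequences}

\begin{cor}
Let $\mathbf G$ be a simply connected, absolutely almost simple group of type $A_{n-1}$, $n\ge3$, over a number field. If $\mathbf G(O_S)$ is infinite and has finite congruence kernel, then $\alpha(\mathbf G(O_S))\le1$.
\end{cor}

\begin{proof}
By \cite[Theorem~1.1]{AKOV2}, the abscissa of such a group depends only on the absolute root system. It therefore equals $\alpha(\SL_n(\Z))$.
\end{proof}

\begin{cor}\label{cor:word}
Let $n\ge3$. In characteristic zero the morphism
\[
\SL_n\times\SL_n\times\SL_n\to\SL_n,\qquad(g_1,g_2,g_3)\mapsto g_1^2g_2^2g_3^2,
\]
is flat, and its fibres are reduced and have rational singularities. In particular, this holds for the $\SL_n$-representation variety of the closed non-orientable surface of Euler characteristic $-1$.
\end{cor}

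\begin{proof}
The property is open on the source, so it suffices to check it at a point defined over a number field $k$. By \cite[Theorem~3.4]{AA1}, it holds at this point provided that the following is true. For every finite extension $k'$ of $k$ there are a local field $F\supset k'$ and a non-negative Schwartz measure on $\SL_n(F)^3$, not vanishing at the point, whose push-forward has a continuous density.

Choose a completion $F$ of $k'$, of residue characteristic greater than $3$, in which the point is integral. Take the Haar measure of $\SL_n(\cO)^3$. By the Frobenius--Schur formula, its push-forward has the Fourier series
\[
\sum_{\theta\in\Irr\SL_n(\cO)}\epsilon_\theta^3\,(\dim\theta)^{-2}\chi_\theta,\qquad\epsilon_\theta\in\{0,\pm1\}.
\]
This series converges uniformly, since $\zeta_{\SL_n(\cO)}(1)$ is finite by Theorem~\ref{thm:growth}(c) and (R1).
\end{proof}

\section{Multiplicities in the principal series}\label{sec:principal}

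In this section the implied constants may depend on $n$, $F$, $\Pi$ and $\eps$.

\subsection{Triangular matrices with small orbits}
We regard $X\in\Mat_n(F/\cO)$ as a map $\cO^n\to(F/\cO)^n$ on column vectors. Let
\[
\mathfrak z_X=\{Y\in\Mat_n(\cO)\mid XY=YX\},\qquad o(X)=[\Mat_n(\cO):\mathfrak z_X].
\]
Let $\mathfrak n$ be the set of strictly upper triangular matrices in $\Mat_n(F/\cO)$. The image of $X$ is isomorphic to $W=\bigoplus_{i=1}^n\cO_{\lambda_i}$ for a partition $\lambda=(\lambda_1,\dots,\lambda_n)$, which we call the type of $X$. Put
\[
A_\lambda=|W|^n,\qquad E_\lambda=|\End W|=q^{\sum_{i,j}\min\{\lambda_i,\lambda_j\}}.
\]

\begin{lem}\label{lem:orbit}
If $X\in\mathfrak n$ has type $\lambda$, then $o(X)\ge A_\lambda$ and $o(X)\ge(A_\lambda/E_\lambda)^2$.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_n$ be the standard basis. For $Y\in\mathfrak z_X$ we have $X(Ye_i)=\sum_{j<i}X_{ji}Ye_j$. So once the first $i-1$ columns of $Y$ are given, the $i$-th column lies in a single coset of $\ker X$. As $\ker X$ has index $|W|$ in $\cO^n$, the first inequality follows.

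Every $Y\in\mathfrak z_X$ preserves the image of $X$. The resulting homomorphism $\mathfrak z_X\to\End W$ has kernel $\mathfrak a=\{Y\mid XY=YX=0\}$. Write $X=g\diag(\pi^{-\lambda_i})\,h$ with $g,h\in G_n$. Then $Y\in\mathfrak a$ if and only if the $(i,j)$ entry of $hYg$ lies in $\mi^{\max\{\lambda_i,\lambda_j\}}$ for all $i,j$. Thus $\mathfrak a$ has index $A_\lambda^2/E_\lambda$ in $\Mat_n(\cO)$, and index at most $E_\lambda$ in $\mathfrak z_X$. This gives the second inequality.
\end{proof}

\begin{lem}\label{lem:triangular}
The number of $X\in\mathfrak n$ of type $\lambda$ is at most $4^n(\lambda_1+1)^{n^2}A_\lambda E_\lambda^{-1/2}$.
\end{lem}

\begin{proof}
Each such $X$ has exactly $|\Aut W|$ factorizations $X=J\circ P$, with $P:\cO^n\to W$ surjective and $J:W\to(F/\cO)^n$ injective. The submodules $W_i=P(\cO e_1+\dots+\cO e_i)$ form a chain
\[
0=W_0\subset W_1\subset\dots\subset W_n=W
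\]
with cyclic quotients. The condition $X\in\mathfrak n$ says that the $i$-th coordinate of $J$ vanishes on $W_i$. For a given chain there are therefore at most $\prod_i|W_i|$ choices of $P$ and at most $\prod_i|W/W_i|$ choices of $J$. This makes at most $A_\lambda$ pairs.

It remains to count the chains. There are at most $(\lambda_1+1)^{n^2}$ possibilities for the types of the $W_i$. Write $\mathrm n(\mu)=\sum_i(i-1)\mu_i$. By the formula for Hall polynomials in \cite[II~(4.13)]{Mac}, a module of type $\mu$ has at most $2q^{\mathrm n(\mu)-\mathrm n(\mu')}$ submodules of type $\mu'$ with cyclic quotient. So there are at most $2^nq^{\mathrm n(\lambda)}$ chains with given types. Finally, $q^{2\mathrm n(\lambda)}\le E_\lambda$ and $|\Aut W|\ge2^{-n}E_\lambda$.
\end{proof}

\begin{prop}\label{prop:small}
The number of $X\in\mathfrak n$ with $o(X)\le M$ is $O(M^{3/4+\eps})$.
\end{prop}

\begin{proof}
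Suppose that $\lambda$ is the type of such an $X$. By Lemma~\ref{lem:orbit} we have $\lambda_1\le\log_qM$ and
\[
A_\lambda E_\lambda^{-1/2}=A_\lambda^{1/2}\,(A_\lambda/E_\lambda)^{1/2}\le M^{1/2}M^{1/4}.
\]
There are at most $(1+\log_qM)^n$ such types, and Lemma~\ref{lem:triangular} applies to each of them.
\end{proof}

\subsection{Multiplicities and degrees}
Assume that $F$ has characteristic zero. For $r$ large, $H=K_n^r$ is a uniform pro-$p$ group with Lie ring $\mathfrak h=\mi^r\Mat_n(\cO)$. We use two known results.

The first is Howe's germ expansion \cite{Howe1}; see also \cite{HV}. If $\Pi$ has finite length and $r$ is large enough, then $\Pi|_H$ is an integral linear combination of the restrictions of the representations $\ind_P^{\GL_n(F)}(\triv)$, where $P$ runs over the standard parabolic subgroups.

The second is the orbit method \cite{Howe2}, \cite[\S2]{JZ}. Identify $X\in\Mat_n(F/\cO)$ with the character $Y\mapsto\psi(\tr(X\cdot\pi^{-r}Y))$ of $\mathfrak h$. There is a bijection $\Omega\mapsto\theta_\Omega$ from the $H$-conjugacy classes in $\Mat_n(F/\cO)$ onto $\Irr H$ such that
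\begin{equation}\label{eq:kirillov}
\chi_{\theta_\Omega}(\exp Y)=|\Omega|^{-1/2}\sum_{X\in\Omega}\psi(\tr(X\cdot\pi^{-r}Y))\qquad(Y\in2\mathfrak h).
\end{equation}
The factor $2$ matters only in residue characteristic $2$. The use of this formula to count the constituents of induced representations follows Kionke and Klopsch \cite{KK}.

\begin{proof}[Proof of Theorem~\ref{thm:principal}]
A constituent of $\Pi|_{G_n}$ of dimension at most $N$ contains a constituent of $\Pi|_H$ of dimension at most $N$. So it is enough to count the latter. Each $\ind_P^{\GL_n(F)}(\triv)$ restricts to a subrepresentation of $V$. Moreover, $V|_H$ is a finite sum of $G_n$-conjugates of $\ind_{B\cap H}^H(\triv)$. By the germ expansion, it therefore suffices to show that
\begin{equation}\label{eq:goal}
\sum_{\theta\in\Irr H,\ \dim\theta\le N}\dim\theta^{B\cap H}=O(N^{1/2+\eps}).
\end{equation}

Average \eqref{eq:kirillov} over the upper triangular $Y\in2\mathfrak h$. The exponential maps these, preserving measure, onto a subgroup of $B\cap H$. We obtain
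\[
\dim\theta_\Omega^{B\cap H}\le|\Omega|^{-1/2}\,\big|\{X\in\Omega\mid2X\in\mathfrak n\}\big|,\qquad\dim\theta_\Omega=|\Omega|^{1/2}.
\]
The stabilizer of $X\in\Omega$ in $H$ is $1+(\mathfrak h\cap\mathfrak z_X)$, so
\[
o(2X)\le o(X)\le q^{rn^2}|\Omega|.
\]
Multiplication by $2$ on $\Mat_n(F/\cO)$ has finite kernel. By Proposition~\ref{prop:small}, the number of $X$ with $2X\in\mathfrak n$ whose class has at most $N^2$ elements is thus $O(N^{3/2+\eps})$. It follows that the representations with $N/2<\dim\theta\le N$ contribute $O(N^{1/2+\eps})$ to \eqref{eq:goal}. Summing over dyadic intervals completes the proof.
\end{proof}

\end{document}
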